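\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\scal}[1]{\langle #1\rangle}
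\newcommand{\wt}[1]{\|#1\|}

\title{H\"ormander's theorem for the fractional Brownian motion\\ with arbitrary Hurst parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
H\"ormander's theorem is known for equations driven by a fractional Brownian motion with Hurst parameter $H>1/4$. We prove it for every $H\in(0,1)$. For any causal, Malliavin regular rough path above the noise, the law of the solution has a smooth density wherever the bracket condition holds. For a suitable such rough path, the condition at the starting point alone gives a smooth density on the whole space. When $H\le 1/4$, this last statement is false for every rough path in a finite Wiener chaos. The proofs rest on a substitute for Norris' lemma, derived from the Maurer--Cartan equation of the signature.
\end{abstract}

\tableofcontents

\section{Introduction}

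Let $V_0,\ldots,V_d$ be smooth vector fields on $\R^n$ and consider the equation
\begin{equation}\label{e:SDE}
X_t=x_0+\int_0^tV_0(X_s)\,ds+\sum_{i=1}^d\int_0^tV_i(X_s)\,dB^i_s\;.
\end{equation}
Denote by $\CO$ the open set where H\"ormander's condition holds, that is, where the brackets
\[
[V_{i_1},[V_{i_2},\ldots,[V_{i_{k-1}},V_{i_k}]\ldots]]\;,\qquad k\ge1,\quad i_1,\ldots,i_k\in\{0,\ldots,d\},\quad i_k\neq0,
\]
span $\R^n$. When $B$ is a Brownian motion, two statements go by the name of H\"ormander's theorem. The \emph{local form}, which is the original one \cite{Hor}, says that the law of $X_t$ has a smooth density in $\CO$, whatever $x_0$ may be. The \emph{starting point form} comes from Malliavin's approach \cite{Mal,KS,Nor}. It says that the law has a smooth density on all of $\R^n$ if $x_0\in\CO$ and the vector fields are $C_b^\infty$, that is, bounded together with all their derivatives.

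Baudoin and Hairer \cite{BH} proved the starting point form for a fractional Brownian motion with Hurst parameter $H>1/2$. For smaller $H$, equation \eqref{e:SDE} is read as a rough differential equation, driven by the canonical lift of $B$ that Coutin and Qian \cite{CQ} constructed for $H>1/4$. In this setting, Cass and Friz \cite{CF} obtained the existence of a density. Smoothness was proved for $H>1/3$ by Hairer and Pillai \cite{HP}, and for $H>1/4$ by Cass, Hairer, Litterer and Tindel \cite{CHLT}, in both cases with the help of the integrability estimates of Cass, Litterer and Lyons \cite{CLL}.

To our knowledge, no version of the theorem is available for $H\le1/4$. There is no canonical lift in this range. In fact, Chevyrev and Ferrucci \cite{ChF} and Han \cite{Han} have shown that, for $d\ge2$, no lift can be computed on each interval from the increments of $B$ on that interval. Lifts do exist \cite{LV}, and explicit ones were given by Unterberger \cite{Unt}, Nualart and Tindel \cite{NT} and Xu \cite{Xu}. These three belong to a finite Wiener chaos, and the last two are causal, meaning adapted to the past of $B$. Each lift gives its own meaning to \eqref{e:SDE}.

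Here we treat both forms of the theorem in the whole range $0<H<1$.
\begin{enumerate}
\item The local form holds for every $H$ and for \emph{every} causal lift whose H\"older bounds hold in the Malliavin--Sobolev norms (Theorem~\ref{theo:local}). This includes the canonical lift and those of \cite{NT,Xu}. Nothing is assumed about $x_0$ or about the growth of the vector fields.
\item For every $H$ there is a lift of this kind for which the starting point form holds too (Theorem~\ref{theo:start}). The theorem of \cite{BH} thus extends to all Hurst parameters.
\item If $H\le1/4$ and $d\ge2$, the starting point form fails for \emph{every} lift in a finite Wiener chaos (Theorem~\ref{theo:false}). Among such lifts, the threshold $1/4$ of \cite{CHLT} is therefore sharp.
\end{enumerate}

The proofs in \cite{BH,HP,CHLT} express the Malliavin derivative of $X_t$ through the Jacobian of the flow, and then apply a version of Norris' lemma. For a general lift this expression is not available, because a perturbation of $B$ changes the later increments of the lift in an unknown way. We only perturb $B$ just before a given time, where causality limits this effect. Lie brackets then appear in the higher Malliavin derivatives of the signature. One time scale yields a weak non-degeneracy estimate, and many scales together yield estimates of arbitrary order.

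Section~\ref{sec:prelim} describes the lifts that we consider. Section~\ref{sec:norris} proves the estimate that replaces Norris' lemma, and Section~\ref{sec:main} deduces the two positive results from it. The lift needed for the second one is built in Section~\ref{sec:lift}. Section~\ref{sec:false} contains the negative result.

\section{Malliavin calculus for lifts of the fractional Brownian motion}\label{sec:prelim}

Let $(B_t)_{t\in\R}$ be a $d$-dimensional fractional Brownian motion with $B_0=0$, and let $\CF_t$ be the completed $\sigma$-field generated by $(B_s)_{s\le t}$. All random variables are functions of $B$. Equations are solved on $[0,1]$; negative times are only there to allow lifts which, like that of \cite{Xu}, use the whole past. We write $\CH$ for the completion of the real step functions under the norm
\begin{equation}\label{e:normH}
\|f\|_\CH^2=\E\Bigl(\int f\,dB^1\Bigr)^2=c_H\int_\R|\xi|^{1-2H}|\hat f(\xi)|^2\,d\xi\;.
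\end{equation}
A \emph{direction} is a path $h$ with $h(0)=0$ and $h'\in C_c^\infty(\R,\R^d)$. By duality, $h$ belongs to the Cameron--Martin space, with squared norm $\|h\|^2=c_H'\int|\xi|^{2H-1}|\widehat{h'}(\xi)|^2d\xi$. We write $D_h$ for the Malliavin derivative along $h$ and $\|\cdot\|_{k,p}$ for the norm of the Sobolev space $\D^{k,p}$, where $p\ge2$; see \cite{Nua}. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:CM}
\P(B\in\CA)^2\le e^{\|h\|^2}\,\P(B+h\in\CA)
\end{equation}
for every measurable set of paths $\CA$.

If $E$ is a finite-dimensional space of directions, then $B=\zeta+B^\perp$, where $\zeta$ is a standard Gaussian vector in $E$, independent of $B^\perp$. Every $F\in\D^\infty=\bigcap_{k,p}\D^{k,p}$ has a version which is smooth in $\zeta$. We always use it, and we write $\nabla$ for the gradient in $\zeta$. Sobolev's embedding on the unit ball of $E$ and the Cameron--Martin formula show that
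\begin{equation}\label{e:sob}
[F]_k:=\max_{j\le k}\sup_{z\in E,\,\|z\|\le1}|\nabla^jF(B+z)|
\quad\text{satisfies}\quad
\bigl\|[F]_k\bigr\|_{L^p}\le C\|F\|_{k+\dim E,\,2p}\;,
\end{equation}
where $C$ depends only on $k$, $p$ and $\dim E$.

For a word $w$ in the letters $0,\ldots,d$, let $|w|$ be its length. Let $\wt w$ be its weight, the letter $0$ having weight $1$ and all other letters weight $H$. We denote by $T^L$ the tensor algebra on $e_0,\ldots,e_d$ truncated above length $L$, and by $u^w$ the coefficient of $w$ in $u\in T^L$. Set $N=\lfloor1/H\rfloor$.

\begin{definition}
A \emph{lift} of $B$ is a random path $(\bB_t)_{t\in[0,1]}$ in the free nilpotent group of step $N$ over $\R^d$, started at the identity and with first level $B$, whose increments $\bB_{s,t}=\bB_s^{-1}\bB_t$ satisfy $\sup_{s<t}|t-s|^{-\alpha|w|}|\bB^w_{s,t}|<\infty$ almost surely for every $\alpha<H$. A lift is called
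\begin{itemize}
\item \emph{causal} if $\bB_t$ is $\CF_t$-measurable for every $t$;
\item \emph{regular} if $\|\bB^w_{s,t}\|_{k,p}\le C_{k,p,\alpha}|t-s|^{\alpha|w|}$ for all $k$, $p$ and $\alpha<H$;
\item \emph{polynomial} if all the $\bB^w_{s,t}$ belong to one finite sum of Wiener chaoses.
\end{itemize}
\end{definition}

Polynomial lifts are regular. Indeed, in a finite sum of chaoses, a family that is bounded in probability is bounded in $L^2$ \cite[Ch.~6]{Jan}, and hence in every $\D^{k,p}$. So the canonical lift for $H>1/4$, and the lifts of \cite[Thm~1.1]{NT} and \cite[Thm~1.1]{Xu}, are regular and causal.

A lift determines the signature $S_{s,t}\in T^L$ of the pair $(t,\bB_t)$, the letter $0$ standing for time \cite[Ch.~9]{FV}. It is the exponential of a Lie element and satisfies Chen's identity $S_{s,t}=S_{s,u}S_{u,t}$.

\begin{lemma}\label{lem:sig}
For a regular causal lift, $S_{s,t}$ is $\CF_t$-measurable and $\|S^w_{s,t}\|_{k,p}\le C|t-s|^{\wt w-\kappa}$ for all $w,k,p$ and $\kappa>0$. The same holds if time is replaced by an adapted vector-valued Lipschitz process $b$, with components of weight $1$, such that $\|b_t-b_s\|_{k,p}\le C_{k,p}|t-s|$.
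\end{lemma}

\begin{proof}
For $\wt w\le1$ this is the assumption. For $\wt w>1$ we use induction on $|w|$. By Chen's identity, $S^w_{s,t}$ is the limit of the Riemann sums over $[s,t]$ of $\Xi_{u,v}=\sum S_{s,u}^{w'}S_{u,v}^{w''}$, the sum running over the splittings $w=w'w''$ into non-empty words. One has $\Xi_{s,t}=0$ and
\[
\Xi_{u,v}-\Xi_{u,r}-\Xi_{r,v}=-\sum S_{u,r}^{w'}S_{r,v}^{w''}\;.
\]
By H\"older's inequality, this is $O(|v-u|^{\wt w-\kappa})$ in $\D^{k,p}$. We conclude by applying the sewing lemma \cite[Lemma~4.2]{FH} in that Banach space.
\end{proof}

From now on, \eqref{e:SDE} is the rough differential equation driven by $(t,\bB_t)$. For $w=i_1\ldots i_k$, let $V_w$ be the differential operator $V_{i_1}\cdots V_{i_k}$. For $u\in T^L$ we set $V_u(x)=\sum_wu^w\,V_w\id(x)$. When $u$ is an iterated bracket of the $e_i$, this is the corresponding bracket of the $V_i$.

Suppose that the lift is regular and that the vector fields are $C_b^\infty$, and let $\Phi_{s,t}$ be the flow of the equation. By Kolmogorov's criterion, the $\alpha$-H\"older norm of $\bB$ has all moments for $\alpha<H$. The Euler estimate for rough differential equations \cite[Cor.~10.15]{FV} then gives, for all $L\ge0$, all $p$ and every smooth $g$ whose derivatives are bounded,
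\begin{equation}\label{e:taylor}
\Bigl\|\sup_{y\in\R^n}\ \sup_{0\le t-s\le\eps}\Bigl|g(\Phi_{s,t}(y))-\sum_{|w|\le L}S^w_{s,t}V_wg(y)\Bigr|\Bigr\|_{L^p}\le C\eps^{(L+1)H/2}\;.
\end{equation}

\section{A substitute for Norris' lemma}\label{sec:norris}

The aim of this section is Proposition~\ref{prop:main}. It states that finitely many perturbations of the noise, made just before a given time, move the solution in every direction outside an event of very small probability.

We fix a regular causal lift, a level $L$ and times $0<\eps\le\tau\le1$. Constants never depend on $\eps$ or $\tau$. An event is \emph{overwhelming} if its complement has probability $O(\eps^p)$ for every $p$.

Let $\varphi$ be a smooth non-decreasing function which is zero on $(-\infty,0]$ and a positive constant on $[1,\infty)$. For $1\le i\le d$ and $0<\sigma\le\eps$, define the direction
\[
h_{i,\sigma}(t)=\sigma^H\varphi\bigl(1+(t-\tau)/\sigma\bigr)\,e_i\;.
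\]
Its norm does not depend on $i$, $\sigma$ or $\tau$, and we normalise $\varphi$ so that it equals $1$. With $S=S_{\tau-\eps,\tau}$, set
\[
\Theta_h=S^{-1}D_hS\in T^L\;.
\]
Let $\fn^L$ be the ideal generated by $e_1,\ldots,e_d$ in the Lie subalgebra of $T^L$ generated by $e_0,\ldots,e_d$. As a Lie algebra, $\fn^L$ is generated by the elements
\[
e_{i,j}=(-\ad e_0)^je_i\;,\qquad 1\le i\le d,\quad j\ge0,
\]
since the subalgebra that they generate is stable under $\ad e_0$.

\begin{lemma}\label{lem:theta}
One has $\Theta_h\in\fn^L$, and the Maurer--Cartan equation
\begin{equation}\label{e:MC}
D_h\Theta_{\tilde h}-D_{\tilde h}\Theta_h=[\Theta_{\tilde h},\Theta_h]
\end{equation}
holds. For $h=h_{i,\sigma}$, one has $\|\Theta_h^w\|_{k,p}\le C\sigma^{\wt w-\kappa}$ for all $w,k,p$ and $\kappa>0$. The part of this $\Theta_h$ made of words with exactly one non-zero letter is
\[
\sum_{j\ge0}c_j\,\sigma^{H+j}e_{i,j}\;,\qquad c_j=\int_0^1\frac{(1-t)^j}{j!}\,d\varphi(t)>0\;.
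\]
\end{lemma}

\begin{proof}
Since $S$ is group-valued, $\Theta_h$ is a Lie element. Its coefficient on $e_0$ is $D_h\eps=0$, so it lies in $\fn^L$. Equation \eqref{e:MC} follows from $D_h\Theta_{\tilde h}=S^{-1}D_hD_{\tilde h}S-\Theta_h\Theta_{\tilde h}$.

For $h=h_{i,\sigma}$, causality gives $D_hS_{\tau-\eps,\tau-\sigma}=0$. Hence $\Theta_h=S_{\tau-\sigma,\tau}^{-1}D_hS_{\tau-\sigma,\tau}$, and the bound follows from Lemma~\ref{lem:sig}. Finally, the parts of $S_{s,\tau}$ with no non-zero letter and with one such letter are $\exp((\tau-s)e_0)$ and
\[
\sum_{l=1}^d\int_s^\tau\exp((t-s)e_0)\,e_l\exp((\tau-t)e_0)\,dB^l_t\;.
\]
The required part of $\Theta_h$ is therefore $\int\exp(-(\tau-t)\ad e_0)\,e_i\,dh^i(t)$.
\end{proof}

The components of $\Theta_h$ with two or more non-zero letters depend on the lift, and we know nothing about them beyond Lemma~\ref{lem:theta}. The next lemma, which is deterministic, shows that no linear form can nevertheless vanish to high order on all the $\Theta_h$.

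\begin{lemma}\label{lem:type}
For every $R\ge1$ there is an integer $m\ge1$, depending only on $R,H,d$ and $\varphi$, with the following property. Let $Z\ge m$. For each $a=(i,\ell)\in\{1,\ldots,d\}\times\{1,\ldots,m\}$, let $\partial_a$ be a constant vector field on a finite-dimensional space $E$, and let $\theta_a\colon E\to\fn^R$ be smooth. Assume that
\begin{enumerate}
\item[(i)] $\partial_a\theta_b-\partial_b\theta_a=[\theta_b,\theta_a]$ for all $a,b$;
\item[(ii)] the part of $\theta_{(i,\ell)}$ with exactly one non-zero letter is $\sum_jc_jZ^{-\ell(H+j)}e_{i,j}$;
\item[(iii)] $|\partial_{a_1}\cdots\partial_{a_k}\theta^w_{(i,\ell)}(0)|\le Z^{1-\ell\wt w}$ for $0\le k\le m$ and all indices and words.
\end{enumerate}
Then, for every linear form $q$ of norm $1$ on $\fn^R$, there are $0\le k\le m$ and $a_0,\ldots,a_k$ such that
\[
|\partial_{a_1}\cdots\partial_{a_k}q(\theta_{a_0})(0)|\ge Z^{-m}\;.
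\]
\end{lemma}

\begin{proof}
Suppose that there is a counterexample for every $m$. We regard $Z$, $\theta_a$, $\partial_a$ and the offending form $q_*$ as sequences indexed by $m$, so that $Z\to\infty$. By a \emph{derivative} of a sequence of functions $f$ we mean a sequence $\partial_{a_1}\cdots\partial_{a_k}f(0)$ with fixed $k\ge0$ and fixed $a_1,\ldots,a_k$; it is defined for large $m$. A sequence of numbers is \emph{negligible} if it is $O(Z^{-M})$ for every $M$.

Let $\CQ$ be the vector space of bounded sequences $q$ of linear forms such that, for every fixed $b$, all derivatives of $q(\theta_b)$ are negligible. By assumption $q_*\in\CQ$. Define
\[
\fa=\{u\in\fn^R\,:\ q(u)\text{ is negligible and }q\circ\ad u\in\CQ\text{ for every }q\in\CQ\}\;.
\]
This is a Lie subalgebra, because $q([u,u'])=(q\circ\ad u)(u')$ and $\ad[u,u']=[\ad u,\ad u']$. We show by induction on $j$ that it contains every $e_{i,j}$. It then follows that $\fa=\fn^R$, so that $q_*\to0$, which is absurd.

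Assume that $e_{i',j'}\in\fa$ for all $i'$ and all $j'<j$. Then $\fa$ contains every element of $\fn^R$ made of words with fewer than $j$ zeros. Fix $a=(i,\ell)$ and put $\sigma=Z^{-\ell}$. By (ii), we can write
\begin{equation}\label{e:split}
c_j\sigma^{H+j}e_{i,j}=\theta_a-\sum_uf_u\,u-\theta'\;,
\end{equation}
where $u$ runs over a fixed finite subset of $\fa$, the sum is the part of $\theta_a$ with fewer than $j$ zeros, and $\theta'$ only contains words of weight at least $j+2H$. By (iii), the derivatives of $f_u$ and of each $\theta_b$ are $O(Z)$, and those of $\theta'$ are $O(Z\sigma^{j+2H})$.

Let $q\in\CQ$. Applying $q$ to \eqref{e:split} gives $q(e_{i,j})=O(Z^{1-\ell H})$. Next, take the bracket of \eqref{e:split} with $\theta_b$ and apply $q$. The derivatives of $q([\theta_a,\theta_b])$ are negligible by (i). So are those of $f_u\,q([u,\theta_b])$, since $q\circ\ad u\in\CQ$. Every derivative of $q([e_{i,j},\theta_b])$ is therefore $O(Z^{2-\ell H})$. As $\ell$ is arbitrary, $e_{i,j}\in\fa$.
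\end{proof}

A lower bound on one derivative only gives a small power in the estimate of a sublevel set. The following lemma will let us accumulate such gains. Its proof is the repeated Cauchy--Schwarz argument familiar from sublevel set estimates, see \cite{CCW}. The related principle that a Hessian of large rank gives negative moments for a Malliavin derivative is used in \cite{HMP}.

\begin{lemma}\label{lem:sublevel}
Let $k,r\ge1$, let $Q=[0,1]^r$, and let $g\colon Q^k\to(\R^r)^{\otimes k}$ be smooth. Regard the mixed derivative $\partial_{s_1}\cdots\partial_{s_k}g(s)$ as an endomorphism of $(\R^r)^{\otimes k}$. Assume that it is the sum of a continuous diagonal matrix, with diagonal entries of modulus at least $1$, and of a matrix of operator norm at most $1/2$. Then $\{|g|\le\delta\}$ has measure at most $C_{k,r}\,\delta^{r/(k2^k)}$.
\end{lemma}

\begin{proof}
Let $\mu$ be this measure. Two points $s,s'\in Q^k$ determine $2^k$ corners, obtained by choosing $s_l$ or $s'_l$ for each $l$. By $k$ applications of the Cauchy--Schwarz inequality, the pairs $(s,s')$ such that $|g|\le\delta$ at every corner have measure at least $\mu^{2^k}$.

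The alternating sum of $g$ over the corners is $\bar M\bigl((s_1'-s_1)\otimes\cdots\otimes(s_k'-s_k)\bigr)$, where $\bar M$ is an average of the mixed derivative. Each entry of the diagonal matrix has constant sign, so $|\bar Mu|\ge|u|/2$ for all $u$. For the above pairs we get $\prod_l|s'_l-s_l|\le2^{k+1}\delta$, and so $|s_l'-s_l|\le4\delta^{1/k}$ for some $l$. Hence $\mu^{2^k}\le C\delta^{r/k}$.
\end{proof}

\begin{proposition}\label{prop:main}
Let $\CK\subset\CO$ be compact and let $p\ge1$. There are numbers $\Lambda\ge2$ and $R$, and a deterministic set $U$ of directions $h_{i,\sigma}$ whose cardinality is bounded independently of $\eps$ and $\tau$, such that, with $\eta=\eps^\Lambda$,
\[
\P\Bigl(\inf_{x\in\CK,\,|v|=1}\ \max_{h\in U}|\scal{v,V_{\Theta_h}(x)}|\le\eta\Bigr)\le C\eta^p
\]
for every $L\ge R$. The constant $C$ may depend on $L$, but $\Lambda$ does not.
\end{proposition}

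\begin{proof}
We apply Lemma~\ref{lem:type} at each of the time scales $\eps,\eps^2,\ldots,\eps^K$. A perturbation at a fine scale hardly affects a quantity attached to a coarser one. This triangular structure can be made nearly diagonal by rescaling the perturbations, and Lemma~\ref{lem:sublevel} then applies. We may assume throughout that $\eps$ is small.

\medskip\noindent\emph{Choice of the parameters.}
By compactness, there are $R_0$ and $c>0$ such that, for all $x\in\CK$ and $|v|=1$, some bracket $u$ of length at most $R_0$, other than $e_0$, satisfies $|\scal{v,V_u(x)}|\ge c$. Choose $R\ge R_0$ with $(R+1)H\ge R_0+1$, and let $m$ be given by Lemma~\ref{lem:type}. Choose an integer $r\ge4m2^m(p+2n)$ and set
\[
K=mr^m,\qquad\Lambda=2(KR_0+1),\qquad Z=\eps^{-H/((m+2)(mK+1))},\qquad\rho=Z^{-m-2}\;.
\]
Let $U$ be the union of the sets
\[
U_A=\{h_{i,\sigma}:\ \sigma=\eps^AZ^{-\ell},\ 1\le i\le d,\ 1\le\ell\le m\}\;,\qquad A=1,\ldots,K,
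\]
and let $E$ be its span. We write $F\prec\gamma$ if $\|F\|_{k,p'}\le C\eps^{-\kappa}\gamma$ for all $k,p'$ and $\kappa>0$. By \eqref{e:sob}, the event $[F]_{m+1}\le Z\gamma$ is then overwhelming. Lemma~\ref{lem:theta} gives $\Theta_h^w\prec\sigma^{\wt w}$ for $h=h_{i,\sigma}\in U$.

In particular, the maps $(x,v)\mapsto\scal{v,V_{\Theta_h}(x)}$ are $1$-Lipschitz on an overwhelming event. The pairs $(x,v)$ admit an $\eta$-net with $O(\eta^{-2n})$ points. It is thus enough to prove that
\begin{equation}\label{e:fixed}
\P\Bigl(\max_{h\in U}|\scal{v,V_{\Theta_h}(x)}|\le2\eta\Bigr)\le C\eta^{p+2n}
\end{equation}
for fixed $x\in\CK$ and $|v|=1$. All the bounds below are uniform in $(x,v)$.

\medskip\noindent\emph{One scale.}
Let $\delta_A$ be the automorphism of $\fn^R$ which multiplies each word $w$ by $\eps^{A\wt w}$. Let $\Theta^A_h$ be the image under $\delta_A^{-1}$ of $\Theta_h$ truncated above length $R$. The linear form $u\mapsto\scal{v,V_{\delta_Au}(x)}$ on $\fn^R$ has a norm $M_A\ge c'\eps^{AR_0}$, and we write it as $M_Aq_A$. For $h\in U_A$, define
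\[
G_h=M_A^{-1}\scal{v,V_{\Theta_h}(x)}\;.
\]
The difference $G_h-q_A(\Theta_h^A)$ only involves words of length greater than $R$, so that
\begin{equation}\label{e:tail}
G_h-q_A(\Theta_h^A)\prec\eps^{A((R+1)H-R_0)}\le\eps\;.
\end{equation}
We claim that the following properties hold on an overwhelming event.
\begin{enumerate}
\item[(a)] $[G_h]_{m+1}\le Z$ for all $h\in U$.
\item[(b)] $[D_{\tilde h}G_h]_m\le Z\eps^H$ whenever $h\in U_A$ and $\tilde h\in U_{A'}$ with $A'>A$.
\item[(c)] For each $A$ there are $0\le k\le m$ and $h_0,\ldots,h_k\in U_A$ with $|D_{h_1}\cdots D_{h_k}G_{h_0}|\ge Z^{-m}/2$.
\end{enumerate}
Property (a) follows from \eqref{e:tail} and $\Theta^A_h\prec1$. For (b), note that $\Theta^A_{\tilde h}\prec\eps^H$, so \eqref{e:MC} gives
\[
D_{\tilde h}\Theta^A_h=D_h\Theta^A_{\tilde h}+[\Theta^A_h,\Theta^A_{\tilde h}]\prec\eps^H\;.
\]
For (c), Lemma~\ref{lem:theta} shows that the maps $z\mapsto\Theta_h^A(B+z)$, $h\in U_A$, satisfy the assumptions of Lemma~\ref{lem:type} on an overwhelming event. We apply that lemma to $q_A$, and use \eqref{e:tail} together with $Z\eps\le Z^{-m}/2$.

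On the event in \eqref{e:fixed}, the choice of $\Lambda$ ensures that
\begin{equation}\label{e:small}
|G_h|\le C\eps\,\eta^{1/2}\qquad\text{for all }h\in U.
\end{equation}
This excludes $k=0$ in (c). Since $K=mr^m$, some $k\in\{1,\ldots,m\}$ then occurs in (c) for at least $r^k$ values of $A$. The number of choices for $k$, for $r^k$ such values and for the corresponding directions is bounded. We fix one choice. It remains to estimate the probability of the set $\CA$ of paths for which (a), (b), \eqref{e:small} and the $r^k$ chosen inequalities from (c) hold.

\medskip\noindent\emph{Many scales.}
Label the chosen values of $A$ by the multi-indices $b=(b_1,\ldots,b_k)\in\{1,\ldots,r\}^k$, and write $h^b_0,\ldots,h^b_k$ for the chosen directions. Let $\nu(b)\in\{1,\ldots,r^k\}$ be the rank of the scale labelled by $b$, counted from the finest to the coarsest. For $s=(s_1,\ldots,s_k)\in Q^k$, with $s_l=(s_{l,1},\ldots,s_{l,r})$, put
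\[
z(s)=\sum_b\rho^{\nu(b)}\sum_{l=1}^ks_{l,b_l}\,h^b_l\;,\qquad
g_b(s)=4Z^m\rho^{-k\nu(b)}\,G_{h_0^b}(B+z(s))\;.
\]
Note that $\|z(s)\|\le K\rho\le1/2$ and that
\begin{equation}\label{e:prefactor}
Z^m\rho^{-k\nu(b)}\le Z^m\rho^{-mK}=Z^{-2}\eps^{-H}\;.
\end{equation}
For $a\in\{1,\ldots,r\}^k$, the entry $(b,a)$ of the mixed derivative of $g$ is
\begin{equation}\label{e:entry}
4Z^m\sum_{b^1,\ldots,b^k}\rho^{\sum_l(\nu(b^l)-\nu(b))}\,\bigl(D_{h_1^{b^1}}\cdots D_{h_k^{b^k}}G_{h_0^b}\bigr)(B+z(s))\;,
\end{equation}
where $b^l$ runs over the multi-indices whose $l$-th entry is $a_l$.

Fix $B$ and suppose that $B+z(s^0)\in\CA$ for some $s^0$. Then the bounds in (a) and (b) are valid at all the points $B+z(s)$. There are three kinds of terms in \eqref{e:entry}.
\begin{itemize}
\item The term $b^1=\cdots=b^k=b$ is present exactly when $a=b$. By (c) and (a), its modulus is at least $4Z^m(Z^{-m}/2-2K\rho Z)\ge1$.
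\item Any other term with $\nu(b^l)\ge\nu(b)$ for all $l$ is bounded by $4Z^m\rho Z=4/Z$, by (a).
\item A term with $\nu(b^l)<\nu(b)$ for some $l$ contains a derivative at a finer scale. It is bounded by $4/Z$, by (b) and \eqref{e:prefactor}.
\end{itemize}
So $g$ satisfies the assumption of Lemma~\ref{lem:sublevel}. Moreover, \eqref{e:small} and \eqref{e:prefactor} give $|g(s)|\le C\eta^{1/2}$ whenever $B+z(s)\in\CA$. For almost every $B$, the set $\{s:B+z(s)\in\CA\}$ therefore has measure at most $C\eta^{r/(2k2^k)}$. By \eqref{e:CM} and Fubini's theorem,
\[
\P(B\in\CA)^2\le e\int_{Q^k}\P(B+z(s)\in\CA)\,ds\le C\eta^{r/(2m2^m)}\;.
\]
By the choice of $r$, this proves \eqref{e:fixed}.
\end{proof}

\section{Smoothness of the density under H\"ormander's condition}\label{sec:main}

We can now state our two main results. For vector fields that are merely smooth, the solution of \eqref{e:SDE} exists up to an explosion time $T$, with $T=\infty$ if it is defined on all of $[0,1]$.

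\begin{theorem}\label{theo:local}
Let $H\in(0,1)$, and let \eqref{e:SDE} be driven by any regular causal lift. For all smooth vector fields $V_0,\ldots,V_d$, all $x_0\in\R^n$ and all $t\in(0,1]$, the restriction to $\CO$ of the measure $\P(X_t\in\cdot\,,\ t<T)$ has a $C^\infty$ density.
\end{theorem}

\begin{theorem}\label{theo:start}
For every $H\in(0,1)$ and every $d$, there is a regular causal lift with the following property. For all $n$, all $C_b^\infty$ vector fields $V_0,\ldots,V_d$ on $\R^n$, all $x_0\in\CO$ and all $t\in(0,1]$, the law of $X_t$ has a $C^\infty$ density on $\R^n$.
\end{theorem}

Both follow from one estimate on oscillatory integrals. To prove it, we replace the solution by a simpler variable on a time interval whose length depends on the frequency. This device is taken from Fournier and Printems \cite{FP}, and the use of Taylor expansions in H\"ormander's theorem goes back to \cite{KS}.

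\begin{lemma}\label{lem:osc}
Let the lift be regular and causal, let the vector fields be $C_b^\infty$, let $\chi\in C_c^\infty(\CO)$ and let $p\ge1$ be an integer. There are $\Lambda$ and $C$ such that the following holds for $0<\eps\le\tau\le1$.

Let $\CG$ be generated by the increments of $B$ on $(-\infty,\tau-\eps]$ and by those on $[\tau,\infty)$. Let an event $\Omega_0$, a point $y\in\R^n$ and a smooth function $f\colon\R^n\to\R$ be $\CG$-measurable. Assume that, on $\Omega_0$,
\begin{equation}\label{e:phase}
\inf_{\R^n}|df|\ge\eps\;,\qquad\max_{1\le k\le p+1}\,\sup_{\R^n}|d^kf|\le1/\eps\;.
\end{equation}
Then $Y=\Phi_{\tau-\eps,\tau}(y)$ satisfies
\[
\bigl|\E\bigl(\mathbf 1_{\Omega_0}\,\chi(Y)\,e^{i\lambda f(Y)}\bigr)\bigr|\le C\lambda^{-p/13}
\qquad\text{for}\quad\eps^{-12\Lambda}\le\lambda\le\eps^{-13\Lambda}\;.
\]
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Apply Proposition~\ref{prop:main} to a compact neighbourhood $\CK\subset\CO$ of the support of $\chi$. This provides $\Lambda$, $R$, $U$ and $\eta=\eps^\Lambda$, and it is enough to bound the expectation by $C\eta^p$. Let $E$ be the span of $U$. Its elements are constant on both half-lines that define $\CG$, so $\Omega_0$, $y$ and $f$ only depend on $B^\perp$.

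Choose $L\ge R$ with $(L+1)H/2>\Lambda(p+14)$, and set $P=\sum_{|w|\le L}S^wV_w\id(y)$. Since $D_hS=S\Theta_h$, the derivative of $P$ along $h\in U$ is
\[
D_hP=\sum_{1\le|w|\le L}\Theta_h^w\sum_{|w'|\le L-|w|}S^{w'}V_{w'}(V_w\id)(y)\;.
\]
By \eqref{e:taylor} and Lemma~\ref{lem:theta}, both $P-Y$ and $D_hP-V_{\Theta_h}(Y)$ are $O(\eps^{(L+1)H/2})$ in every $L^{p'}$. Hence, on an overwhelming event,
\begin{equation}\label{e:approx}
|P-Y|+\max_{h\in U}|D_hP-V_{\Theta_h}(Y)|\le\eta^{p+14}\;.
\end{equation}
As $\lambda/\eps\le\eta^{-14}$, we may replace $Y$ by $P$ in the expectation, at a cost $O(\eta^p)$.

Put $F=f(P)$ and work on $\Omega_0$. If \eqref{e:approx} holds and $\chi(P)\ne0$, then $Y\in\CK$. Outside the exceptional event of Proposition~\ref{prop:main}, we then have
\[
|\nabla F|\ge\max_{h\in U}|\scal{df(P),D_hP}|\ge\eps(\eta-\eta^{p+14})\ge\eta^2\;.
\]
Let $\psi$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Up to another error $O(\eta^p)$, our expectation equals
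\[
\E\bigl(\mathbf 1_{\Omega_0}\,a\,e^{i\lambda F}\bigr)\;,\qquad a=\chi(P)\,\psi\bigl(\eta^{-4}|\nabla F|^2\bigr)\;.
\]
Set $W=\nabla F/|\nabla F|^2$ and $\mathcal La=\scal{\zeta,W}a-\operatorname{div}(aW)$. Since $W\cdot\nabla e^{i\lambda F}=i\lambda e^{i\lambda F}$, integrating by parts $p$ times in the Gaussian variable $\zeta$ bounds the last expectation by $\lambda^{-p}\,\E(\mathbf 1_{\Omega_0}|\mathcal L^pa|)$.

Let $\Gamma$ stand for any random variable whose moments are bounded uniformly in the data. By \eqref{e:phase} and Lemma~\ref{lem:sig}, $|\nabla^kF|\le\Gamma/\eta$ for $1\le k\le p+1$. On the support of $a$ one has $|\nabla F|^2\ge\eta^4/2$, so that $|\nabla^ja|\le\Gamma\eta^{-6j}$ and $|\nabla^jW|\le\Gamma\eta^{-5-6j}$ for $j\le p$. These bounds justify the integrations by parts and give $|\mathcal L^pa|\le\Gamma\eta^{-11p}$. The claim follows, because $\lambda\ge\eta^{-12}$.
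\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:local}]
Let $\chi\in C_c^\infty(\CO)$. It suffices to show that $\E(\mathbf 1_{t<T}\,\chi(X_t)e^{i\lambda\scal{v,X_t}})$ decays faster than any power of $\lambda$, uniformly in $|v|=1$.

Make the vector fields compactly supported, without changing them within distance $2$ of the support of $\chi$, and let $\Phi$ be the flow of the new equation. By \eqref{e:taylor} with $L=0$, on an overwhelming event one has $|\Phi_{s,u}(y)-y|<1$ for all $y$ and all $t-\eps\le s\le u\le t$. On this event, a solution of either equation that lies in the support of $\chi$ at time $t$ stays within distance $1$ of it during $[t-\eps,t]$. It therefore solves both equations on that interval.

Up to an error smaller than any power of $\eps$, our expectation is thus the one in Lemma~\ref{lem:osc}, with $\tau=t$, $\Omega_0=\{t-\eps<T\}$, $y=X_{t-\eps}$ on $\Omega_0$, and $f=\scal{v,\cdot}$. These data are $\CG$-measurable by causality. Taking $\eps=\lambda^{-1/(12\Lambda)}$ gives the bound $C\lambda^{-p/13}$ for large $\lambda$, and $p$ is arbitrary.
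\end{proof}

For Theorem~\ref{theo:start}, we use the noise just after time $0$ and let the flow carry the resulting smoothness to time $t$. This requires the following lift, which is constructed in the next section.

\begin{proposition}\label{prop:lift}
For $H\le1/4$, there is a regular causal lift with the following properties.
\begin{enumerate}
\item[(i)] If $\eps=2^{-\ell}$ for an integer $\ell\ge1$, the increments of $\bB$ on $[\eps,1]$ are functions of those of $B$ on $[\eps,1]$.
\item[(ii)] For $C_b^\infty$ vector fields and every $k\ge1$, the variables $\sup_y\bigl(|d^k\Phi_{s,t}(y)|+|d\Phi_{s,t}(y)^{-1}|\bigr)$ are bounded in every $L^p$, uniformly in $0\le s\le t\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theo:start}]
For $H>1/4$, the canonical lift has the required property \cite{BH,CHLT}. For $H\le1/4$ we take the lift of Proposition~\ref{prop:lift}. Let $\chi\in C_c^\infty(\CO)$ be equal to $1$ near $x_0$, fix $p$, and let $\Lambda$ be given by Lemma~\ref{lem:osc}. For large $\lambda$ there is $\eps=2^{-\ell}\le t$ with $\eps^{-12\Lambda}\le\lambda\le\eps^{-13\Lambda}$. Given $|v|=1$, set
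\[
\tau=\eps\;,\qquad y=x_0\;,\qquad f=\scal{v,\Phi_{\eps,t}(\cdot)}\;,
\]
so that $Y=X_\eps$ and $f(Y)=\scal{v,X_t}$. By (i), $f$ is $\CG$-measurable. By (ii), the event $\Omega_0$ on which \eqref{e:phase} holds is overwhelming. So is the event $\chi(X_\eps)=1$, by \eqref{e:taylor}. Lemma~\ref{lem:osc} gives $|\E e^{i\lambda\scal{v,X_t}}|\le C\lambda^{-p/13}$, and $p$ is arbitrary.
\end{proof}

\section{Construction of a lift with integrable flow}\label{sec:lift}

In this section $H\le1/4$. We first lift H\"older paths in a causal way. The scheme is that of Lyons and Victoir \cite{LV}, combined with a sewing lemma for exponents below $1$, as in Broux and Zambotti \cite{BZ}. We need a sewing map that does not look into the future.

\begin{lemma}\label{lem:sew}
Let $0<\alpha<\gamma<1$. Let $(\Xi_{s,t})_{s\le t\le1}$ be continuous with values in a Banach space, with $\Xi_{s,t}=\Xi_{s\vee0,t\vee0}$. Assume that, for $s\le u\le t$,
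\[
|\Xi_{s,t}|\le|t-s|^\alpha\;,\qquad|\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}|\le|t-s|^{\gamma-\alpha}|t-u|^\alpha\;.
\]
Then $I_t=\sum_{j\ge1}2^{j-1}\int_{t-2^{-j}}^t\Xi_{u-2^{-j},u}\,du$ satisfies $|I_t-I_s-\Xi_{s,t}|\le C|t-s|^\gamma$ for $0\le s\le t\le1$.
\end{lemma}

\begin{proof}
Let $I^j$ be the $j$-th term of the series. Choose $\sigma=2^{-J}$ with $\sigma/2<t-s\le\sigma$. Put $F_u=\Xi_{s-\sigma,u}$, and let $F^j_u$ be the average of $F$ over $[u-2^{-j},u]$. For $u\in[s,t]$ and $j>J$, the second assumption gives $I^j_u=F^j_u-F^{j-1}_u+O(\sigma^{\gamma-\alpha}2^{-j\alpha})$. Therefore
\[
\sum_{j>J}I^j_u=F_u-F^J_u+O(\sigma^\gamma)\;.
\]
The same assumption gives $\frac d{du}I^j_u=2^j\Xi_{u-2^{-j},u}-2^{j-1}\Xi_{u-2^{1-j},u}+O(2^{j(1-\gamma)})$. Since $\gamma<1$, it follows that
\[
\frac d{du}\sum_{j\le J}I^j_u=\sigma^{-1}\Xi_{u-\sigma,u}+O(\sigma^{\gamma-1})=\frac d{du}F^J_u+O(\sigma^{\gamma-1})\;.
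\]
Hence $I_t-I_s=F_t-F_s+O(\sigma^\gamma)=\Xi_{s,t}+O(\sigma^\gamma)$.
\end{proof}

\begin{lemma}\label{lem:LV}
To each path $x\colon[0,1]\to\R^d$ that starts at $0$ and is $\alpha$-H\"older for all $\alpha<H$, one can associate a path $\mathbf x$ above $x$ in the free nilpotent group of step $N$, such that $\mathbf x_t$ only depends on $x|_{[0,t]}$ and
\[
|\mathbf x^w_{s,t}|\le C|t-s|^{\alpha|w|}\qquad\text{for every }\alpha<H,
\]
with $C$ depending on $x$ only through a bound on its $\alpha$-H\"older norm. If $x$ is random and $\alpha$-H\"older as a map into every $\D^{k,p}$, then this estimate also holds in every $\D^{k,p}$.
\end{lemma}

\begin{proof}
Suppose that $\mathbf x$ has been constructed in step $l-1$, where $2\le l\le N$. Let $g_t$ be the exponential, in step $l$, of $\log\mathbf x_t$, and let $\Xi_{s,t}$ be the part of degree $l$ of $\log(g_s^{-1}g_t)$. It is a polynomial in $(\mathbf x_s,\mathbf x_t)$ that vanishes on the diagonal, so it is $O(|t-s|^\alpha)$. By the Campbell--Hausdorff formula, $\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}$ is a sum of brackets of total degree $l$, each involving components of both $\log\mathbf x_{s,u}$ and $\log\mathbf x_{u,t}$. Lemma~\ref{lem:sew} thus applies to a multiple of $\Xi$, with $\gamma=l\alpha<1$. Since $I_t$ is central, $g_t\exp(-I_t)$ is the required path in step $l$. By H\"older's inequality, the same argument works in the spaces $\D^{k,p}$.
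\end{proof}

Applied to $B$ itself, this lemma produces a polynomial lift, and Theorem~\ref{theo:false} shows that such a lift cannot serve our purpose. We apply it only to a bounded part of $B$, and add the remainder by ordinary integration. The remainder is controlled by Borell's inequality, an idea borrowed from \cite{CLL}.

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
We first lift a fractional Brownian motion $\beta$ on $[0,1]$, extended by $0$ to negative times. Let $\beta^{(j)}$ be the piecewise linear path that takes the value $\beta_{(l-1)2^{-j}}$ at each time $l2^{-j}$. On $[0,1]$ one has $\beta^{(0)}=0$ and $\beta^{(j)}\to\beta$. Expanding $\beta^{(j)}-\beta^{(j-1)}$, we obtain
\[
\beta_t=\sum_{j\ge1}\sum_{l=1}^{2^j}2^{-jH}\xi_{jl}\,(1-|2^jt-l|)_+\;,
\]
where
\[
\xi_{jl}=\begin{cases}2^{jH}\bigl(\beta_{(l-1)2^{-j}}-\beta_{(l-2)2^{-j}}\bigr)&\text{if $l$ is even},\\[2pt]
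2^{jH-1}\bigl(\beta_{(l-1)2^{-j}}-\beta_{(l-3)2^{-j}}\bigr)&\text{if $l$ is odd}.\end{cases}
\]
Each $\xi_{jl}$ is known at the time when the corresponding hat function starts, and its components have variance at most $1$.

Let $\psi\in C_c^\infty(\R^d,[0,1])$ be equal to $1$ on the unit ball. Define $x$ by replacing $\xi_{jl}$ by $\xi_{jl}\psi(\xi_{jl}/j)$ in the series, and put $b=\beta-x$. Both processes are adapted. The new coefficients are $O(j)$, both uniformly and in every $\D^{k,p}$. So, for $\alpha<H$, the path $x$ is $\alpha$-H\"older with a \emph{deterministic} constant, and it is $\alpha$-H\"older in $\D^{k,p}$. The coefficients of $b$ are $O(e^{-cj^2})$ in $\D^{k,p}$, and almost surely only finitely many of them are non-zero. Hence $b$ is Lipschitz, both almost surely and in $\D^{k,p}$. Its total variation is at most
\[
\Gamma(\beta)=2\sum_{j,l}2^{-jH}|\xi_{jl}|\,\mathbf 1_{|\xi_{jl}|>j}\;.
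\]

We claim that $\E e^{a\Gamma(\beta)}<\infty$ for all $a$. Choose $M$ so large that the set $\CA$ of paths with $|\xi_{jl}|\le M+j/2$ for all $j,l$ has probability at least $1/2$. Let $\omega\in\CA$, and let $h$ be an element of the Cameron--Martin space of norm at most $\varrho$. The covariances of $\xi_{jl}$ and $\xi_{jl'}$ are $O((1+|l-l'|)^{2H-2})$. This is summable in $l'$, so $\sum_l|\xi_{jl}(h)|^2\le C\varrho^2$ for every $j$.

If $j\ge4M$ and $|\xi_{jl}(\omega+h)|>j$, then $|\xi_{jl}(h)|>j/4$ and $|\xi_{jl}(\omega+h)|\le4|\xi_{jl}(h)|$. Such a level $j$ therefore contributes at most
\[
C2^{-jH}\min(2^{j/2}\varrho,\varrho^2)\le C2^{-jH/2}\varrho^{2-H}
\]
to $\Gamma(\omega+h)$. The other levels contribute at most $C(1+\varrho)$. Borell's inequality \cite{Bor} says that the paths $\omega+h$ fill a set of probability at least $1-e^{-\varrho^2/2}$. Thus $\P(\Gamma(\beta)>C(1+\varrho^{2-H}))\le e^{-\varrho^2/2}$, which proves the claim.

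Now lift $x$ by Lemma~\ref{lem:LV} and translate the result by $b$. This gives a lift $\boldsymbol\beta$ of $\beta$. Its components are sums of joint iterated integrals of $(\mathbf x,b)$, so it is regular and causal by Lemma~\ref{lem:sig}, whose proof only uses the bounds on $\mathbf x$. Fix $q\in(1/H,N+1)$. The standard estimate for translations \cite[Sec.~9.4]{FV} bounds its homogeneous $q$-variation:
\begin{equation}\label{e:qvar}
\|\boldsymbol\beta\|_{q\text{-var};[s,t]}\le C\bigl(\|\mathbf x\|_{q\text{-var};[s,t]}+\|b\|_{1\text{-var};[s,t]}\bigr)\le C\bigl(1+\|b\|_{1\text{-var};[s,t]}\bigr)\;.
\end{equation}

We apply this construction to each of the fractional Brownian motions
\[
\beta^\ell_u=2^{\ell H}\bigl(B_{2^{-\ell}(1+u)}-B_{2^{-\ell}}\bigr)\;,\qquad u\in[0,1],\quad\ell\ge1.
\]
Scaling back defines the increments of $\bB$ on $[2^{-\ell},2^{1-\ell}]$, with regularity bounds that are uniform in $\ell$. Chen's identity then defines them on $(0,1]$. The pieces $J$ into which the points $2^{-\ell}$ cut an interval $[s,t]$ satisfy $\sum|J|^\alpha\le C|t-s|^\alpha$, so that
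\[
\|\bB^w_{s,t}\|_{k,p}\le C\Bigl(\sum_J|J|^\alpha\Bigr)^{|w|}\le C|t-s|^{\alpha|w|}\;.
\]
By Kolmogorov's criterion, $\bB$ extends to a regular causal lift on $[0,1]$. It satisfies (i) by construction.

Summing the rescaled bounds \eqref{e:qvar} gives $\|\bB\|_{q\text{-var};[s,t]}\le C+C\mu([s,t])$, where $\mu$ is an atomless random measure of total mass at most $\Gamma_*=\sum_\ell2^{-\ell H}\Gamma(\beta^\ell)$. By Jensen's inequality, $\Gamma_*$ has exponential moments of all orders. Any interval can be cut into at most $1+\Gamma_*$ pieces of $\mu$-measure at most $1$. On each piece, the $q$-variation of $\bB$ is bounded by a deterministic constant. So are, by \cite[Prop.~11.11]{FV}, the derivatives of orders $1,\ldots,k$ of the flow and of its inverse. By the chain rule, the variables in (ii) are bounded by $C^{1+\Gamma_*}$, which has all moments.
\end{proof}

\begin{remark}
This lift singles out the times $2^{-\ell}$. We do not know whether the lift in Theorem~\ref{theo:start} can be chosen self-similar with stationary increments when $H\le1/4$.
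\end{remark}

\begin{remark}
Causality cannot be dropped from Theorem~\ref{theo:local}. Let $H\le1/2$ and $d=2$. Replace the area $A_{s,t}$ of a polynomial lift by $A_{s,t}-(t-s)A_{0,1}$, and rebuild the higher levels as in the proof of Lemma~\ref{lem:LV}. The new lift is polynomial, and its area over $[0,1]$ is zero. The equation on $\R^3$ whose solution consists of $B$ and its area has $\CO=\R^3$, but this solution has no density at time $1$.
\end{remark}

\section{Failure of the starting point form for polynomial lifts}\label{sec:false}

For $H>1/4$, the lift in Theorem~\ref{theo:start} can be taken polynomial. We finally show that this is impossible for $H\le1/4$. In particular, the starting point form is false for the lifts of \cite{Unt,NT,Xu}, although the local form holds for the last two.

\begin{theorem}\label{theo:false}
Let $H\le1/4$ and $d\ge2$. For every polynomial lift, causal or not, there are smooth compactly supported vector fields on $\R^2$, a point $x_0\in\CO$ and a time $\tau\in(0,1]$ such that the law of $X_\tau$ has no locally bounded density.
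\end{theorem}

The reason is that the second level of the lift on some interval depends at least quadratically on the noise outside that interval. This is a variant of the non-locality theorems of \cite{ChF,Han}. As in \cite{ChF}, the proof combines Chen's identity with a projection onto a Wiener chaos.

\begin{lemma}\label{lem:quad}
Under the same assumptions, there are $0\le s<t\le1$ and a direction $h$, constant on $[s,t]$, such that $\P(D_h^2\bB^{12}_{s,t}\ne0)>0$.
\end{lemma}

\begin{proof}
Identify the closed span of the products $\int f\,dB^1\int g\,dB^2$ with $\CH\otimes\CH$, and let $k_{s,t}$ be the orthogonal projection of $\bB^{12}_{s,t}$ onto it. By \eqref{e:normH} and Sobolev's embedding, $\CH\subset L^{1/H}(\R)$. Since $1/H\ge2$, Minkowski's inequality gives a continuous embedding $\CH\otimes\CH\subset L^{1/H}(\R^2)$. The lift being regular, it follows that $\|k_{s,t}\|_{L^{1/H}}\le C|t-s|^{3H/2}$.

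Suppose that the lemma is false. Let $h_1e_1$ and $h_2e_2$ be directions that are constant on $[s,t]$. By polarisation,
\[
\iint k_{s,t}(u,v)\,h_1'(u)\,h_2'(v)\,du\,dv=\E\,D_{h_1e_1}D_{h_2e_2}\bB^{12}_{s,t}=0\;.
\]
So $k_{s,t}(u,v)=0$ for almost all $u,v\notin[s,t]$. Cut $[0,1]$ into $M$ equal intervals $J_1,\ldots,J_M$. Chen's identity gives
\[
k_{0,1}=\sum_ik_{J_i}+\sum_{i<j}\mathbf 1_{J_i}\otimes\mathbf 1_{J_j}\;.
\]
At almost every point, at most two of the $k_{J_i}$ are non-zero. Hence $\int|\sum_ik_{J_i}|^{1/H}\le CM\cdot M^{-3/2}$. Letting $M\to\infty$, we find that $k_{0,1}=\mathbf 1_{\{0<u<v<1\}}$, and therefore
\[
\hat k_{0,1}(\xi,\xi')=\frac{\hat{\mathbf 1}_{[0,1]}(\xi')-\hat{\mathbf 1}_{[0,1]}(\xi+\xi')}{i\xi}\;.
\]
This has modulus at least $c/|\xi|$ when $|\xi+\xi'|\le1$ and $|\xi|$ is large. By \eqref{e:normH}, we get $\|k_{0,1}\|^2_{\CH\otimes\CH}\ge c\int_C^\infty\xi^{-4H}d\xi=\infty$, a contradiction.
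\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:false}]
Take $s$, $t$ and $h$ from Lemma~\ref{lem:quad}. For each $\lambda$, one has almost surely $\bB^{12}_{s,t}(B+\lambda h)=\Pi(\lambda)$, where $\Pi(\lambda)=\sum_j\lambda^jD_h^j\bB^{12}_{s,t}/j!$ is a random polynomial. Its degree is at least $2$ with positive probability. For some large $M$, the event
\[
\Omega_0=\Bigl\{\sup_{[0,1]}|B|\le M\ \text{ and }\ |\Pi(\lambda)|\ge\lambda^2/M\text{ for all }\lambda\ge M\Bigr\}
\]
therefore has positive probability.

Let $\psi$ be smooth and $4M$-periodic, with $\psi(\theta)=\theta$ near $[-M,M]$, and consider the rough integral $I_u=\int_0^u\psi(B^1)\,dB^2$. Restrict $\lambda$ to the unbounded set on which $\lambda h^1(s)\in4M\mathbb Z$. Since $h$ is constant on $[s,t]$, we have, almost surely on $\Omega_0$,
\[
(I_t-I_s)(B+\lambda h)=B^1_s(B^2_t-B^2_s)+\Pi(\lambda)\;.
\]
For large $\lambda$, inequality \eqref{e:CM}, applied to the shift $-\lambda h$, then gives
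\[
\P\bigl(|I_t-I_s|\ge\lambda^2/(2M)\bigr)\ge\P(\Omega_0)^2e^{-\lambda^2\|h\|^2}\;.
\]
Consequently there are $\tau\in\{s,t\}$, a number $a=\pm8M\|h\|^2$ and $c>0$ such that
\begin{equation}\label{e:heavy}
\P\bigl(e^{aI_\tau}\le\delta\bigr)\ge c\sqrt\delta
\end{equation}
along a sequence of values $\delta=e^{-2\lambda^2\|h\|^2}$ tending to $0$. Since $I_0=0$, we have $\tau>0$.

Parametrise an annulus in $\R^2$ by $(\theta,y)\in(\R/4M\mathbb Z)\times[0,1]$, with angle $\pi\theta/(2M)$ and radius $1+y$. Extend
\[
V_1=\partial_\theta\;,\qquad V_2=a\,\psi(\theta)\,y(1-y)\,\partial_y
\]
to smooth compactly supported vector fields, and let all the other $V_i$ be zero. At $x_0=(0,1/2)$ one has $[V_1,V_2]=(a/4)\,\partial_y$, so that $x_0\in\CO$. By the chain rule, the solution is given by $\theta_u=B^1_u$ and $y_u=(1+e^{-aI_u})^{-1}\le e^{aI_u}$. By \eqref{e:heavy}, the ring $\{0\le y\le\delta\}$, whose area is $O(\delta)$, contains $X_\tau$ with probability at least $c\sqrt\delta$ for arbitrarily small $\delta$. This rules out a locally bounded density.
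\end{proof}

\end{document}
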